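\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\def\di{\partial}
\numberwithin{equation}{section}

\begin{document}
\parskip=\smallskipamount

\title[H-principle for holomorphic symplectic forms]
{H-principle for holomorphic symplectic forms with prescribed volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every continuous nondegenerate $(2,0)$-form on a Stein manifold
of dimension $2n$ is homotopic to a holomorphic symplectic form $\omega$ in any
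given cohomology class, with approximation on holomorphically convex sets. The
volume form $\omega^n$ can be prescribed as well, subject only to topological
conditions.
\end{abstract}

\maketitle

\section{Introduction and results}

A $2$-form $\omega$ on a manifold of dimension $2n$ is nondegenerate if
$\omega^n$ has no zeros, and symplectic if it is also closed. By a theorem of
Gromov \cite{Gr}, a nondegenerate form on a smooth open manifold can be deformed
through nondegenerate forms to a symplectic form in any given cohomology class.

For holomorphic forms on a general complex manifold this fails. A primary Hopf
surface has topologically trivial canonical bundle but no nonzero holomorphic
$2$-form, and removing a point changes neither fact. The natural setting for the
question is a Stein manifold $X$. The closest results known to us are local.
Forstneri\v{c} \cite{F3} deformed formal complex contact structures to
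holomorphic ones on a Stein domain diffeotopic to $X$, and showed that a Runge
theorem on convex sets would give structures on all of $X$. Giraldo and
S\'anchez Arellano \cite{GS} treated a large class of open holomorphic
relations, with applications to structures of symplectic type. Their solutions
are defined near a skeleton of $X$. Here we solve the symplectic existence
problem on all of $X$, with its given complex structure. We also solve the
nonlinear system $d\omega=0$, $\omega^n=\Omega$ for a given volume form $\Omega$.

Our starting point is the Gromov--Eliashberg removal of singularities
(\S 2.1.5 in \cite{Gr}), in the explicit form given to it by Kolari\v{c}
\cite{Ko} for immersions. Write a nondegenerate form in coordinates as
$\sigma=\omega+\sum\varphi_j\wedge dx_j$ with $\omega$ closed. The power
$\sigma^n$ depends on $\varphi_j$ only through its value on one vector field
$L$. A solution of $Lf=\varphi_j(L)$ would therefore allow us to put $df$ in
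place of $\varphi_j$. This equation need not be solvable. However, if $L$ is
semi-transversal to $\Sigma=\{Lx_1=0\}$, Kolari\v{c}'s integration by parts
formula solves it along $\Sigma$, and a multiple of $dx_1$ absorbs the remainder.
We can thus exchange the $\varphi_j$ for differentials in turn, keeping the volume
form, until a single term $dx_1\wedge\beta$ is left (proposition \ref{replace}).
On a totally real handle one oscillation removes this term, with an explicit
effect on the volume form.

The second ingredient is a Runge theorem for symplectic forms (theorem
\ref{runge}). It carries the solution from one handle to the next, following the
scheme of \cite{F1,F3}. It also lets us undo the change of the volume form
caused by the oscillation.

For a closed holomorphic $2$-form $\theta$ and a $1$-form $\lambda$ we write
\[
\omega_\lambda=\theta+d\lambda,\qquad
T(\lambda)=n\int_0^1\lambda\wedge(\theta+s\,d\lambda)^{n-1}\,ds,
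\]
so that $\omega_\lambda^n=\theta^n+dT(\lambda)$. Sup norms $|\cdot|_K$ refer to a
fixed Hermitian metric.

\begin{theorem}\label{main}
Let $X$ be a Stein manifold of dimension $2n\geq 2$, let $\theta$ be a closed
holomorphic $2$-form on $X$, and let $\sigma$ be a continuous nondegenerate
$(2,0)$-form on $X$. Assume that $\sigma=\omega_{\lambda_0}$, with $\lambda_0$
holomorphic, near a compact $\cO(X)$-convex set $K$, which may be empty.

For every $\epsilon>0$ there are a holomorphic $1$-form $\lambda$ on $X$ and a
homotopy $\sigma_t$ of nondegenerate $(2,0)$-forms on $X$ such that
\begin{enumerate}
\item[(i)] $\sigma_0=\sigma$ and $\sigma_1=\omega_\lambda$,
\item[(ii)] $|\lambda-\lambda_0|_K<\epsilon$ and $|\sigma_t-\sigma|_K<\epsilon$
for all $t\in[0,1]$.
\end{enumerate}
\end{theorem}

\begin{theorem}[prescribed volume]\label{volume}
In theorem \ref{main} assume also that $\sigma^n$ equals
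$\Omega=\theta^n+d\Theta$ for a holomorphic $(2n-1)$-form $\Theta$ on $X$, and
that $T(\lambda_0)-\Theta$ is exact near $K$. Then we can arrange that
$\sigma_t^n=\Omega$ for all $t$. In particular $\omega_\lambda^n=\Omega$.
\end{theorem}

\begin{remark}
The form $T(\lambda_0)-\Theta$ is automatically closed. A condition on its
periods is needed for approximation: if $\omega_\lambda^n=\Omega$ on $X$, then
$T(\lambda)-\Theta$ has integral zero over every cycle that bounds in $X$.
We do not treat parametric versions of these theorems.
\end{remark}

\begin{theorem}[approximation on convex sets]\label{runge}
A holomorphic symplectic form $\omega$ near a compact convex set
$K\subset\C^{2n}$ is a uniform limit, on a neighborhood of $K$, of holomorphic
symplectic forms $\omega_\nu$ on $\C^{2n}$. If $\omega^n$ has constant
coefficient, we can take $\omega_\nu^n=\omega^n$.
\end{theorem}

\begin{corollary}\label{cor}
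Let $X$ be a Stein manifold of dimension $2n$ and $a\in H^2(X,\C)$.
\begin{enumerate}
\item The class $a$ contains a holomorphic symplectic form if and only if $X$
has a continuous nondegenerate $(2,0)$-form. For $\dim X=4$ this holds if and
only if $c_1(X)=0$ in $H^2(X,\mathbb Z)$.
\item A holomorphic volume form $\Omega$ is the $n$-th power of a closed
holomorphic form in the class $a$ if and only if $[\Omega]=a^n$ and $\Omega$ is
the $n$-th power of a continuous $(2,0)$-form. For $\dim X=4$ the last
condition always holds.
\end{enumerate}
\end{corollary}

\begin{proof}
Holomorphic forms compute the complex cohomology of a Stein manifold. So the
general statements are theorems \ref{main} and \ref{volume} with $K=\emptyset$.
For $\dim X=4$, the forms with $\sigma^2=\Omega$ are the sections of a bundle
whose fiber is a smooth affine quadric in $\C^6$, homotopy equivalent to $S^5$.
A section exists because $X$ has the homotopy type of a complex of dimension at
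most $4$. Finally, $X$ has a holomorphic volume form exactly when $c_1(X)=0$.
\end{proof}

\begin{example}
By the corollary, the quadric $\{z_1^2+\cdots+z_5^2=1\}\subset\C^5$ has a
holomorphic symplectic form. It has no algebraic one. Indeed $H^2=0$, while its
algebraic volume form is unique up to a constant and has nonzero integral over
$S^4$.
\end{example}

\section{Proof of the main theorems}

We prove theorems \ref{main} and \ref{volume} together, calling them the
{\it free case} and the {\it volume case}. Put $m=2n$, and write $u\equiv v$ if
$u-v$ is exact. A {\it formal solution} is a continuous nondegenerate
$(2,0)$-form, required in the volume case to have $n$-th power $\Omega$.
A {\it solution} is a holomorphic $1$-form $\lambda$ with $\omega_\lambda$
nondegenerate, required in the volume case to satisfy $T(\lambda)\equiv\Theta$.

Formal solutions are the sections of a smooth fiber bundle. Hence a homotopy
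between two of them over a compact set extends to a neighborhood, and can then
be cut off in the time variable.

A Stein compact is a compact set with a basis of Stein neighborhoods. When a
sequence is defined or converges {\it near} a set, the neighborhood does not
depend on the index. On a Stein manifold, exact holomorphic forms tending to $0$
have holomorphic primitives tending to $0$. This follows from the open mapping
theorem, since exactness of a closed form is tested by periods.

\begin{proof}[Proof of theorems \ref{main} and \ref{volume}]
For compact sets $A\subset A'$ write $A\prec A'$ if the following holds. Let
$\sigma$ be a formal solution on $X$ which equals $\omega_\lambda$ near $A$ for a
solution $\lambda$, and let $\epsilon>0$. Then there are a solution $\lambda'$
near $A'$ and a homotopy of formal solutions $\sigma_t$ on $X$ with
\[
\sigma_0=\sigma,\quad \sigma_1=\omega_{\lambda'}\text{ near }A',\quad
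|\lambda'-\lambda|_A<\epsilon,\quad |\sigma_t-\sigma|_A<\epsilon .
\]
This relation is transitive, and it suffices to construct the homotopy over $A'$.

(1) {\bf Choosing an exhaustion.} Take a strongly plurisubharmonic Morse
exhaustion $\rho$, and put $X_b=\{\rho\leq b\}$. We choose it so that $0$ is a
regular value, $K\subset X_0$, and the hypotheses on $\lambda_0$ hold near $X_0$.
We use the following standard description of the critical levels
(\S 6 in \cite{F1}, \S\S 3.10--3.11 in \cite{F2}, and \cite{FK}).

After a small change of $\rho$, each critical level $c$ contains one critical
point, of some index $k$, near which
\[
\rho=c-\sum_{j\leq k}x_j^2+\sum_{j>k}x_j^2+\sum_j\kappa_jy_j^2 .
\]
Here $\kappa_j\geq1$, with strict inequality for $j\leq k$. The coordinates
$z_j=x_j+iy_j$ arise from arbitrary centered ones by a linear change, so we take
$z_j\in\cO(X)$. For small $c_0>0$ let
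$E=\{z\in\R^k\times\{0\}:|z|^2\leq c_0\}$. The sets $X_b\cup E$ with
$c-c_0\leq b<c$ are Stein compacts. There are $t_0\in(0,c_0)$ and a strongly
plurisubharmonic function $\tau$ on $\{\rho<c+3c_0\}$, with no critical values
in $(0,2c_0]$, such that $\{\tau\leq2c_0\}$ is compact and
\begin{equation}\label{tau}
X_{c-c_0}\cup E\subset\{\tau\leq0\}\subset X_{c-t_0}\cup E,\qquad
X_{c+c_0}\subset\{\tau\leq2c_0\}.
\end{equation}
(For $k=0$ take $\tau=\rho-c$ on the new component and $\rho-c+t_0$ elsewhere.)

(2) {\bf Crossing regular levels.} If $[b,b']$ contains no critical value, then
$X_b\prec X_{b'}$. Indeed, proposition \ref{noncritical} gives $\lambda'$. The
forms $\sigma$ and $\omega_{\lambda'}$ are close on $X_b$, so they are joined
there by a short homotopy. It extends to a homotopy between them over $X_{b'}$,
because $X_b$ is a strong deformation retract of $X_{b'}$. The same argument
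applies to the sublevel sets of $\tau$.

(3) {\bf Crossing a critical level.} By step (2) and proposition \ref{handle},
\[
X_{c-c_0}\prec X_{c-t_0}\prec X_{c-t_0}\cup E .
\]
By (\ref{tau}), the neighborhood on which we now have a solution contains
$\{\tau\leq\delta\}$ for some $\delta>0$. Step (2) for $\tau$ takes us from there
to $\{\tau\leq2c_0\}$. All these sets contain $X_{c-c_0}$, so
$X_{c-c_0}\prec X_{c+c_0}$.

(4) {\bf Passing to the limit.} Choose regular values $0=b_0<b_1<\cdots$ tending
to infinity. Then $X_{b_j}\prec X_{b_{j+1}}$ for all $j$. Apply these relations
in succession, with errors decreasing fast enough to preserve nondegeneracy on
each $X_{b_j}$ and with sum less than $\epsilon$. The solutions converge on
compacts to a holomorphic form $\lambda$. Run the $j$-th homotopy on
$[1-2^{-j},1-2^{-j-1}]$. The resulting path converges on compacts to
$\omega_\lambda$ as $t\to1$ and has the required properties.
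\end{proof}

The next lemma is Moser's method \cite{Mo}, with primitives taken into account.
It is important that the maps $\phi_t$ do not depend on $\lambda$.

\begin{lemma}\label{transport}
Let $\Theta_t$ be a piecewise linear path of holomorphic $(m-1)$-forms on an open
set $U$, with $\Omega_t=\theta^n+d\Theta_t$ nowhere zero. Define $Y_t$ by
$\iota_{Y_t}\Omega_t=\di_t\Theta_t$. Let $\phi_t$ be the inverse of the flow of
$-Y_t$ from time $0$ to time $t$, and suppose that all $\phi_t$ are defined on
$U'\subset U$. Then $\phi_t^*\Omega_0=\Omega_t$. If $T(\lambda)\equiv\Theta_0$ on
$U$, the forms
\begin{equation}\label{transp}
\lambda_t=\lambda+\int_0^t\iota_{Y_s}\phi_s^*\omega_\lambda\,ds
\end{equation}
satisfy $\omega_{\lambda_t}=\phi_t^*\omega_\lambda$ and
$T(\lambda_t)\equiv\Theta_t$ on $U'$.
\end{lemma}

\begin{proof}
The first claim follows from $\di_t\Omega_t=d\iota_{Y_t}\Omega_t$, and the second
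from $\di_t\phi_t^*\omega_\lambda=d\iota_{Y_t}\phi_t^*\omega_\lambda$. For any
path of $1$-forms we have $\lambda\wedge d\dot\lambda\equiv\dot\lambda\wedge d\lambda$,
and hence
\[
\di_tT(\lambda)\equiv n\dot\lambda\wedge\int_0^1
\di_s\big(s(\theta+s\,d\lambda)^{n-1}\big)\,ds
=n\dot\lambda\wedge\omega_\lambda^{n-1}.
\]
For the path (\ref{transp}) the right side is
$\iota_{Y_t}\omega_{\lambda_t}^n=\iota_{Y_t}\Omega_t=\di_t\Theta_t$.
\end{proof}

Compact sets $A,B$ form a {\it Cartan pair} if $A\cup B$ and $C=A\cap B$ are Stein
compacts and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$.
Forstneri\v{c}'s splitting lemma (theorem 4.1 in \cite{F1}) gives the following.
If injective holomorphic maps $\gamma_\nu$ tend to the identity near $C$, then for
large $\nu$ we have $\gamma_\nu\circ\alpha_\nu=\beta_\nu$ near $C$, where
$\alpha_\nu$ and $\beta_\nu$ are injective holomorphic maps tending to the identity
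near $A$ and near $B$ respectively. We use it as it is used for contact forms in
\cite{F3}.

\begin{lemma}\label{glue}
Let $(A,B)$ be a Cartan pair, and let $\omega_\nu^A$, $\omega_\nu^B$ be holomorphic
symplectic forms near $A$ and $B$. Suppose that near $C$ their differences are
exact and both sequences tend to the same symplectic form. Then for large $\nu$
there are symplectic forms $\omega_\nu$ near $A\cup B$, equal to
$\alpha_\nu^*\omega_\nu^A$ near $A$ and to $\beta_\nu^*\omega_\nu^B$ near $B$,
where $\alpha_\nu$ and $\beta_\nu$ tend to the identity.
\end{lemma}

\begin{proof}
Near $C$ write $\omega_\nu^B-\omega_\nu^A=d\mu_\nu$ with $\mu_\nu\to0$. The fields
$V_t$ given by $\iota_{V_t}(\omega_\nu^A+t\,d\mu_\nu)=-\mu_\nu$ tend to $0$. Their
time one maps $\gamma_\nu$ tend to the identity and satisfy
$\gamma_\nu^*\omega_\nu^B=\omega_\nu^A$. Splitting $\gamma_\nu$ gives
$\beta_\nu^*\omega_\nu^B=\alpha_\nu^*\omega_\nu^A$ near $C$.
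\end{proof}

No bounds on the forms away from $C$ are needed. Wherever one of the two given
sequences converges near a point of its set, $\omega_\nu$ has the same limit. If
the $n$-th powers of both sequences tend to $\Omega$, then $\omega_\nu^n\to\Omega$
near all of $A\cup B$.

\begin{proposition}\label{noncritical}
Let $\rho$ be smooth and strongly plurisubharmonic on an open set on which $\theta$
is given, and in the volume case also $\Theta$, with $\Omega$ nowhere zero. Suppose
that $\{\rho\leq b'\}$ is compact and $[b,b']$ contains no critical value. Then a
solution near $\{\rho\leq b\}$ can be approximated on this set, with its first
derivatives, by solutions near $\{\rho\leq b'\}$.
\end{proposition}

\begin{proof}
At a point of $Z=\{b\leq\rho\leq b'\}$ take centered coordinates in which $z_m$ is
the Levi polynomial of $\rho$. Then $\rho$ is strongly convex near the origin,
whatever the other coordinates are. In the volume case write
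$\Omega=J\,dz_1\wedge\cdots\wedge dz_m$ and replace $z_1$ by $\int_0^{z_1}J\,dz_1$,
so that $\Omega$ becomes constant. Cover $Z$ by finitely many small coordinate
balls $O_i$ of this kind. Choose smooth $\chi_i\geq0$ with compact support in
$O_i$, such that $\sum\chi_i\leq1$ with equality on $Z$. For small $\delta>0$ the
functions
\[
\rho_i=\rho-\delta(\chi_1+\cdots+\chi_i)
\]
and their convex combinations are strongly plurisubharmonic, and are strongly
convex and noncritical on each $\overline O_j$. If $b\leq e\leq b'-\delta$, the
sets $\{\rho_i\leq e\}$ lead from $\{\rho\leq e\}$ to $\{\rho\leq e+\delta\}$.
So it suffices to pass from $A=\{\rho_{i-1}\leq e\}$ to $D=\{\rho_i\leq e\}$.

Put $B=D\cap\overline O_i$. Then $(A,B)$ is a Cartan pair with union $D$, and
$C=A\cap\overline O_i$ is convex. The inclusion $A\subset D$ is a homotopy
equivalence, so $C\neq\emptyset$ unless $B=\emptyset$. Let $\lambda$ be a solution
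near $A$. Theorem \ref{runge} approximates $\omega_\lambda$ near $C$ by symplectic
forms near $B$. Lemma \ref{glue} gives symplectic forms $\omega_\nu$ near $D$ which
equal $\alpha_\nu^*\omega_\lambda$ near $A$. In the volume case
$\omega_\nu^n\to\Omega$ near $D$.

Let $U_A=\{\rho_{i-1}<e'\}$ and $U_D=\{\rho_i<e'\}$ be small neighborhoods of $A$
and $D$, with $e'>e$. They are Stein and have finite dimensional cohomology. The
inclusion is a homotopy equivalence, and $U_A$ is Runge in $U_D$ since it is a
sublevel set of a plurisubharmonic function. As $\alpha_\nu$ is homotopic to the
inclusion, $\omega_\nu-\omega_\lambda=d\mu_\nu$ on $U_A$ with $\mu_\nu\to0$.
Restriction is bijective on $H^2$ and $H^1$, so $\omega_\nu=\omega_{\lambda_\nu}$
on $U_D$, with $\lambda_\nu-\lambda-\mu_\nu$ exact on $U_A$. By the Runge property
we can change $\lambda_\nu$ by a differential so that $\lambda_\nu\to\lambda$ on
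$U_A$. This settles the free case.

In the volume case put $u_\nu=T(\lambda_\nu)-\Theta$. Since $du_\nu\to0$ on $U_D$,
we have $du_\nu=dv_\nu$ with $v_\nu\to0$. The closed forms $u_\nu-v_\nu$ converge
on $U_A$ to an exact form, so their classes tend to $0$ in $H^{m-1}(U_D,\C)$. Hence
$T(\lambda_\nu)\equiv\Theta_\nu$ for holomorphic forms $\Theta_\nu\to\Theta$ on
$U_D$. Apply lemma \ref{transport} to the segment from $\Theta_\nu$ to $\Theta$.
For large $\nu$ it gives solutions near $D$, and they tend to $\lambda$ near $A$.
\end{proof}

\section{Approximation on convex sets}

In this section we prove theorem \ref{runge}. We use lemmas \ref{transport} and
\ref{glue}, but not proposition \ref{noncritical}. Call a holomorphic symplectic
form on an open subset of $\C^m$ {\it admissible}, where in the volume case we
also require its $n$-th power to be a given constant form $\Omega$.

\begin{definition}
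A compact set in the domain of an admissible form $\omega$ is {\it good} for
$\omega$ if it has a neighborhood $V$ with this property: for every ball
containing $V$, the form $\omega|_V$ is a uniform limit of admissible forms on that
ball. A {\it box} is a product of compact intervals, possibly points, in the $2m$
real coordinates.
\end{definition}

Goodness is invariant under complex affine changes of coordinates. We will also use
the following correction in the volume case. Suppose that $\omega_\nu$ are
symplectic near a compact convex set and $\omega_\nu^n\to\Omega$ there. Then the
first claim of lemma \ref{transport}, with $\theta=0$, gives maps tending to the
identity which pull $\omega_\nu$ back to admissible forms.

Approximations on two adjacent sets are close to each other only near the
intersection. To glue them on a large set, we first pull them back by a map that
folds a whole separating wall into this small region. We write points of $\C^m$ as
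$(w,z)$, with $z=z_m=x+iy$.

\begin{lemma}\label{fold}
Let $\Delta\subset\C$ be compact and convex. Let $I_1,\ldots,I_l$ be disjoint closed
segments, with $I_j$ meeting $\Delta$ only at its endpoint $p_j$. Let
$N_j\subset\C^m$ be convex open sets meeting $\{z=p_j\}$, and let
$Z_j\subset\C^{m-1}\times I_j$ be compact sets with $Z_j\cap\{z=p_j\}\subset N_j$.

Then there is an entire map $G:\C^m\to\C^m$ with Jacobian $1$ and
$G(Z_j)\subset N_j$ for all $j$. It can be chosen arbitrarily close to the
identity, with its first derivatives, on a given compact subset of
$\C^{m-1}\times\Delta$.
\end{lemma}

\begin{proof}
Replace $\Delta$ by a small closed convex neighborhood and shorten the segments.
The hypotheses persist, and the discarded parts of $Z_j$ are relatively compact in
$N_j$. By the Cauchy estimates it now suffices to make $G$ uniformly close to the
identity over $\Delta$.

Choose $w_j$ with $(w_j,p_j)\in N_j$, and let $s$ be arc length on $I_j$ measured
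from $p_j$. Define continuous maps $u,b$ on $\Gamma=\Delta\cup\bigcup I_j$. On
$\Delta$ put $u=0$ and $b=0$. On $I_j$ put
\[
u=\begin{cases}Ms/\delta,&s\leq\delta,\\ M+i(s-\delta)/\delta,&s\geq\delta,\end{cases}
\qquad b=(1-e^{-u})w_j .
\]
Fix $z_0\in\Delta$. Integrating within $\Gamma$, set
\begin{equation}\label{G}
G(w,z)=\big(e^{-u(z)}w+b(z),\psi(z)\big),\qquad
\psi(z)=z_0+\int_{z_0}^ze^{(m-1)u(\xi)}\,d\xi .
\end{equation}
This map is the identity over $\Delta$. Over $I_j$ we have
$|\psi-p_j|\leq3\delta e^{(m-1)M}$, and the first component is
$w_j+e^{-u}(w-w_j)$.

Let $(w,z)\in Z_j$. For $s\geq\delta$ the first component is $w_j+O(e^{-M})$. For
$s\leq\delta$ it is a convex combination of $w_j$ and $w$, and for small $\delta$
the point $(w,p_j)$ lies in a fixed compact subset of $N_j$. Taking $M$ large and
then $\delta$ small gives $G(Z_j)\subset N_j$.

The complement of $\Gamma$ is connected. By Mergelyan's theorem we may replace
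$u,b$ by polynomials close to them on $\Gamma$. Then (\ref{G}) is entire, with
Jacobian $e^{-(m-1)u}\psi'=1$.
\end{proof}

\begin{lemma}\label{box}
Every box in the domain of an admissible form $\omega$ is good.
\end{lemma}

\begin{proof}
(1) {\bf Points.} Near a point $p$, Darboux's theorem gives $\omega=\phi^*\omega_p$,
where $\omega_p$ is the constant form equal to $\omega$ at $p$. The map $\phi$ sends
a small ball biholomorphically onto a convex domain, and in the volume case it has
Jacobian $1$. By the Anders\'en--Lempert theorem (\cite{A,AL}, see \S 4.9 in
\cite{F2}), a biholomorphism between convex domains in $\C^m$, $m\geq2$, is a limit
on compacts of automorphisms of $\C^m$. These can be taken with Jacobian $1$ if the
given map has Jacobian $1$. Pulling back $\omega_p$ by them shows that $\{p\}$ is
good.

A box can therefore be cut by a grid into good boxes. It remains to show that a box
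$Q$ is good if a real coordinate hyperplane cuts it into two good boxes. We may
assume that these are $Q^\pm=Q\cap\{\pm x\geq0\}$. Let $V^\pm$ be convex
neighborhoods of them as in the definition, and put $N=V^+\cap V^-$. Choose a box
$Q'=\Delta_1\times\cdots\times\Delta_m$ whose halves lie in $V^\pm$ and whose
interior contains a compact neighborhood $Q''$ of $Q$. Let $P\supset Q'$ be a closed
polydisc with center $0$ and arbitrarily large radius $R$.

(2) {\bf Folding a wall into $N$.} Fix a small $\eta\in(0,1)$. For $j<m$, Hilbert's
lemniscate theorem gives a polynomial $q_j$ with $|q_j|<1$ on $\Delta_j$ and
$\inf|q_j|>1$ outside the $\eta$-neighborhood of $\Delta_j$. Define an automorphism
$\Phi=(\Phi_1,\ldots,\Phi_m)$ with Jacobian $1$ by
\[
\Phi_1=z_1,\qquad \Phi_{j+1}=z_{j+1}+q_j(\Phi_j)^k .
\]
(Shears by high powers are used in a similar way by Rosay and Rudin \cite{RR}.)
As $k\to\infty$, it tends to the identity near $Q'$.

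At a point of $P$, the inequality $|\Phi_{j+1}|\leq R+1$ implies
$|q_j(\Phi_j)|^k\leq2R+1$. For large $k$ it follows that $\Phi_j$ is within $\eta$ of
$\Delta_j$, and in particular $|\Phi_j|\leq R+1$. Descending induction on $j$ shows
that, if $\eta$ was small enough,
\begin{equation}\label{wall}
\Phi(P)\cap\{z\in\Delta_m\cap i\R\}\subset N .
\end{equation}
Let $I_1,I_2\subset i\R$ be long segments issuing from the top and the bottom of
$\Delta_m$. Apply lemma \ref{fold} with $Z_j=\Phi(P)\cap\{z\in I_j\}$ and $N_j=N$,
taking $G$ close to the identity on $Q'$ and on the compact set in (\ref{wall}).
Then $H=G\circ\Phi$ has Jacobian $1$, is as $\mathcal C^1$-close to the identity on
$Q''$ as we wish, and satisfies
\[
H(P\cap\{\re\Phi_m=0\})\subset N .
\]

(3) {\bf Gluing.} For $\delta>0$ the sets $A^\pm=P\cap\{\pm\re\Phi_m\geq-\delta\}$
form a Cartan pair. If $\delta$ and the preceding errors are small, then
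$H(A^+\cap A^-)\subset N$ and $H(A^\pm\cap Q'')\subset V^\pm$. With $H$ now fixed,
choose admissible forms $\omega_\nu^\pm$ on an open ball containing $H(P)$ which tend
to $\omega$ on $V^\pm$. The forms $H^*\omega_\nu^\pm$ are admissible and exact, and
tend to $H^*\omega$ near $A^+\cap A^-$. Lemma \ref{glue} and the volume correction
give admissible forms near $P$ which tend to $H^*\omega$ on $Q''$. Since $H^*\omega$
is arbitrarily close to $\omega$ there, and $Q''$ does not depend on $R$, the box
$Q$ is good.
\end{proof}

The next lemma removes a face of a convex set. Cutting along arcs in one complex
variable follows an idea used for maps from Riemann surfaces by Alarc\'on and
Forstneri\v{c} \cite{AF}.

\begin{lemma}\label{face}
Let $P$ be compact and convex, and let $\omega$ be admissible near
$K=P\cap\{x\leq0\}\neq\emptyset$. Suppose that all slices $P\cap\{z=iy\}$, $y\in\R$,
are good. Then $\omega$ can be approximated on $K$ by admissible forms near $P$.
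\end{lemma}

\begin{proof}
We may assume that $F=P\cap\{x=0\}$ is nonempty. By compactness there are
$-\infty=y_0<y_1<\cdots<y_l=\infty$ and convex open sets $N_j$, each with the
property in the definition of goodness, such that
\[
F_j=F\cap\{y_{j-1}\leq y\leq y_j\}\subset N_j .
\]
We choose the finite $y_j$ so that their slices are nonempty. Apply lemma \ref{fold}
with $\Delta$ the projection of $K$, with long horizontal segments going right from
the points $iy_j$, and with the open sets $N_j\cap N_{j+1}$. We obtain $G$ close to
the identity on $K$, with $G(F_j)\subset N_j$ and
\[
G(P\cap\{x\geq0,\ y=y_j\})\subset N_j\cap N_{j+1}.
\]
For small $\delta>0$ put
\[
A=P\cap\{x\leq\delta\},\qquad
B_j=P\cap\{x\geq0,\ y_{j-1}-\delta\leq y\leq y_j+\delta\}.
\]
Then $G^*\omega$ is defined near $A$, and $G$ maps $B_j\cap A$ and
$B_j\cap B_{j\pm1}$ into $N_j$.

Take admissible forms $\omega_\nu^j$ on an open ball containing $G(P)$ which tend to
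$\omega$ on $N_j$. Use lemma \ref{glue} to glue the sequences $G^*\omega_\nu^j$ on
$B_1,\ldots,B_l$ in this order. All the unions and intersections involved are
convex. The resulting sequence near $P\cap\{x\geq0\}$ tends to $G^*\omega$ near
$P\cap\{0\leq x\leq\delta\}$. Glue it to the constant sequence $G^*\omega$ on $A$,
and correct the volume. We get admissible forms near $P$ which tend on $K$ to
$G^*\omega$, a form as close to $\omega$ as we wish.
\end{proof}

\begin{proof}[Proof of theorem \ref{runge}]
We show by induction on $k$ that $F\times Q$ is good for every admissible form near
it, whenever $F\subset\C^k$ is compact and convex and $Q\subset\C^{m-k}$ is a box.
For $k=0$ this is lemma \ref{box}.

Let $k\geq1$. After enlarging both factors slightly, it suffices to approximate on
$F\times Q$ itself, with $F$ a polytope. Write $F=F_0\cap H_1\cap\cdots\cap H_q$,
where $F_0$ is a box and the $H_i$ are closed half-spaces, and put
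$F_i=F_0\cap H_1\cap\cdots\cap H_i$. In suitable affine coordinates on $\C^k$ we have
$H_i=\{\re z_k\leq0\}$. The slices of $F_{i-1}\times Q$ by the hyperplanes
$\{z_k=iy\}$ are products of a convex set in $\C^{k-1}$ and a box. By induction they
are good for every admissible form near $F_i\times Q$. Lemma \ref{face}, in the
variable $z_k$, approximates any such form by admissible forms near
$F_{i-1}\times Q$. After $q$ steps we reach the box $F_0\times Q$, to which lemma
\ref{box} applies.

For $k=m$ we find that all compact convex sets are good. Apply this to a convex
neighborhood of $K$ and then to an exhausting sequence of closed balls, with rapidly
decreasing errors. The limit is admissible on $\C^m$.
\end{proof}

\section{Solving $Lf|_\Sigma=g$ and extending across a handle}

In this section $K=X_{c-t_0}$ and $E\subset\R^m$ are as in step (1) of the proof of
the main theorems. Let $\Lambda\subset\R^m$ be a closed ball in the coordinate
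neighborhood, containing $E$ in its interior. We identify $(p,0)$-forms along $\R^m$
with complex valued $p$-forms on $\R^m$, by $dz_j\mapsto dx_j$. For holomorphic forms
this commutes with $d$. Smooth functions, forms and vector fields are complex valued
and defined near $\Lambda$ in $\R^m$. An {\it extension} of a holomorphic form near
$K$ is a smooth form of this kind which agrees with it near $K\cap\Lambda$.

The following is the formula of \cite{Ko}, section 3, with its remainder term kept.
Semi-transversality is defined in section \ref{semi}.

\begin{lemma}\label{parts}
Let $g$ be a smooth function. Suppose that $L$ is semi-transversal to
$\Sigma=\{s=0\}$ on $\supp g$. Then there are smooth functions $f,a$, supported in
$\supp g$, with
\[
Lf+as=g .
\]
\end{lemma}

\begin{proof}
By hypothesis $D=\sum_{k=0}^r|L^ks|^2$ is positive on $\supp g$ for some $r$. The
functions $g_k=g\,\overline{L^ks}/D$, extended by zero, are smooth and satisfy
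$\sum_kg_kL^ks=g$. Put
\[
f=\sum_{k=1}^r\sum_{i=0}^{k-1}(-1)^i(L^ig_k)\,L^{k-1-i}s,\qquad
a=\sum_{k=0}^r(-1)^kL^kg_k .
\]
When $L$ is applied, the inner sum telescopes to $g_kL^ks-(-1)^k(L^kg_k)s$.
\end{proof}

Let $\sigma$ be a smooth formal solution which equals $\omega_\lambda$ near $K$, for a
solution $\lambda$.

\begin{proposition}\label{replace}
There are an extension $\lambda'$ of $\lambda$ and a smooth $1$-form $\beta$,
vanishing near $K$, such that
\[
\sigma'=\omega_{\lambda'}+dx_1\wedge\beta
\]
is joined to $\sigma$ on $\Lambda$ by a homotopy which is fixed near $K$ and has
constant $n$-th power.
\end{proposition}

\begin{proof}
Extend $\lambda$ by a cutoff function. For $n=1$ nothing more is needed, so let
$n\geq2$. Write $\sigma=\omega_\lambda+\sum_{i=2}^m\varphi_i\wedge dx_i$, with all
$\varphi_i$ vanishing near $K$. Suppose that we have reached a nondegenerate form
\[
\sigma'=\omega_{\lambda'}+dx_1\wedge\beta+\sum_{i\geq j}\varphi_i\wedge dx_i .
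\]
With $dx=dx_1\wedge\cdots\wedge dx_m$, define a vector field $L$ by
\begin{equation}\label{L}
n\,\varphi\wedge dx_j\wedge(\sigma')^{n-1}=\varphi(L)\,dx
\quad\text{for all $1$-forms }\varphi .
\end{equation}
Then $(\sigma'+\varphi\wedge dx_j)^n=(\sigma')^n+\varphi(L)\,dx$. Put $s=Lx_1$. By
lemma \ref{generic}, after an arbitrarily small change of $\lambda'$ away from $K$,
the field $L$ is semi-transversal to $\{s=0\}$ on $\supp\varphi_j$ near $\Lambda$.
Lemma \ref{parts} gives $f,a$, vanishing near $K$, with $Lf+as=\varphi_j(L)$.

The form $\varphi=df+a\,dx_1-\varphi_j$ annihilates $L$. Hence the homotopy
$\sigma'+t\varphi\wedge dx_j$ has constant $n$-th power. At its end the term with
$\varphi_j$ is gone, $\lambda'$ has become $\lambda'+f\,dx_j$, and $\beta$ has become
$\beta+a\,dx_j$.

After the steps $j=2,\ldots,m$, the form $\sigma'$ has the required shape. Its $n$-th
power has been affected only by the small perturbations, so the ratio to $\sigma^n$ can
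be kept within $1/2$ of $1$ throughout. Since $dx_1\wedge(\sigma')^{n-1}$ has no zeros
and $(\sigma')^n$ is affine in $\beta$, a linear change of $\beta$ away from $K$ returns
this ratio to $1$ along a segment. Finally, divide the whole homotopy by the principal
$n$-th root of the ratio.
\end{proof}

The last term is removed by one oscillation, of the kind used in convex integration
\cite{Gr}. In the volume case write $T(\lambda)=\Theta+d\eta$ near $K$ with $\eta$
holomorphic, and extend $\eta$ by a cutoff function.

\begin{lemma}\label{oscillate}
For each $N>0$ there are an extension $\lambda''$ of $\lambda$, a function $h$
vanishing near $K$, and a homotopy $\sigma'_t$ fixed near $K$, such that on $\Lambda$
\[
\sigma_0'=\sigma',\qquad (\sigma_t')^n=e^{th}\sigma^n,\qquad
\omega_{\lambda''}=\sigma_1'+O(1/N).
\]
Both $h$ and $\sigma'_t$ are bounded independently of $N$. In the volume case there is
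also a smooth path $\Theta_t$ of extensions of $T(\lambda)$ with
\[
\Theta_0=\Theta+d\eta,\qquad\Theta_1=T(\lambda''),\qquad
\theta^n+d\Theta_t=e^{th}\Omega+O(1/N).
\]
\end{lemma}

\begin{proof}
Define $\vartheta(u)$ by $2\pi u=\vartheta+\frac12\sin\vartheta$, and put
$\zeta(u)=4e^{i\vartheta(u)}$. This is a smooth function of period $1$, with
$\int_0^1\zeta\,du=1$ and $\int_0^1\zeta^k\,du=0$ for $k\geq2$. Therefore
$\int_0^1e^{-v\zeta}\,du=1-v$ for all $v\in\C$. It follows that
\[
r(v,u)=\frac{e^{-v\zeta(u)}-1}{v},\qquad \Gamma(v,u)=\int_0^u(1+r(v,u'))\,du'
\]
are entire in $v$ and periodic in $u$.

Put $\gamma=n\beta\wedge(\sigma')^{n-1}$ and define the function $v$ by
$dx_1\wedge\gamma=v\,\sigma^n$. Set $h=-v\,\zeta(Nx_1)$ and
\[
\sigma'_t=\sigma'+t\,r(tv,Nx_1)\,dx_1\wedge\beta,\qquad
\lambda''=\lambda'+\frac1N\,\Gamma(v,Nx_1)\,\beta .
\]
Then $(\sigma'_t)^n=(1+tv\,r(tv,Nx_1))\sigma^n=e^{th}\sigma^n$, and differentiation gives
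$\omega_{\lambda''}=\sigma_1'+O(1/N)$.

In the volume case $\omega_{\lambda'}^n=(1-v)\Omega$. So the forms
\[
\Xi_t=(1-t)(\Theta+d\eta)+tT(\lambda')+\frac tN\,\Gamma(tv,Nx_1)\,\gamma
\]
satisfy
\[
\theta^n+d\Xi_t=(1-tv)\Omega+(tv+e^{th}-1)\Omega+O(1/N)=e^{th}\Omega+O(1/N).
\]
In particular $d(T(\lambda'')-\Xi_1)=O(1/N)$. Take
$\Theta_t=\Xi_t+t(T(\lambda'')-\Xi_1)$.
\end{proof}

\begin{proposition}\label{handle}
We have $K\prec K\cup E$.
\end{proposition}

\begin{proof}
We may assume that the given formal solution $\sigma$ is smooth. Apply proposition
\ref{replace} and lemma \ref{oscillate}, and fix a large $N$. Choose sublevel sets
$K\Subset K_1\Subset K_2\Subset K_3$ of $\rho$, so close to $K$ that all the data are
holomorphic and unchanged near $K_3$. Put $S=K_1\cup E$.

(1) {\bf Holomorphic approximation.} Let $u$ be an extension of a function holomorphic
near $K_3$. We claim that its $1$-jet can be approximated on $S$ by $1$-jets of functions
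holomorphic near $S$.

Mergelyan's theorem for a Stein compact with an attached totally real manifold
(theorem 20 in \cite{FFW}) gives a holomorphic $u_1$ which is close to $u$ uniformly on
$K_3$ and in the intrinsic $\mathcal C^1$ norm on $E$. The normal derivatives
$\di_j(u-u_1)|_E$, $j>k$, are then small near $K_2$. By the same theorem they are close
on $E$ to holomorphic functions $b_j$ that are small on $K_2$. The function
$u_1+\sum_{j>k}b_jz_j$ proves the claim. The claim also holds for forms, since their
bundles are direct summands of trivial holomorphic bundles.

Approximate $\lambda''$ in this way by a holomorphic form $\tilde\lambda$. Over $S$ we
join $\sigma$ to $\omega_{\tilde\lambda}$ by the homotopy of proposition \ref{replace},
then $\sigma'_t$, then a short segment. This path stays arbitrarily close to $\sigma$ on
$K_1$, which proves the free case.

(2) {\bf A path of volume forms.} In the volume case fix a fine partition of $[0,1]$.
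Approximate $\eta$ by $\tilde\eta$, and approximate $\Theta_t$ at the interior partition
points, as in step (1). Use $\Theta+d\tilde\eta$ and $T(\tilde\lambda)$ at the endpoints,
and interpolate linearly. We obtain a piecewise linear path $\tilde\Theta_t$ of
holomorphic forms on a Stein neighborhood $U$ of $S$, with the following properties:
\begin{enumerate}
\item[(a)] $\tilde\Theta_0\equiv\Theta$ and $\tilde\Theta_1=T(\tilde\lambda)$;
\item[(b)] $\Omega_t=\theta^n+d\tilde\Theta_t$ has no zeros on $U$, and its ratio to
$e^{th}\Omega$ is within $1/2$ of $1$ on $S$;
\item[(c)] $\di_t\tilde\Theta_t$ and $\Omega_t-\Omega$ are as small as we wish on $K_1$.
\end{enumerate}
Here (b) holds because $N$ is large, and (c) holds because $\Theta_t$ is independent of
$t$ near $K_3$.

(3) {\bf Restoring the volume form.} Take a strongly plurisubharmonic exhaustion of $U$.
Choose two of its sublevel sets $S\Subset D\Subset D'$, with no critical value in the
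closed interval between their levels. We follow $\tilde\Theta_t$ backwards from $t=1$ to
$t=0$. Divide $[0,1]$ into finitely many intervals, so short that on each of them the
maps of lemma \ref{transport} send a neighborhood of $D$ into $D'$. This subdivision
depends only on the path and on $D,D'$.

Let $[t',t]$ be one of these intervals, and suppose we have a solution for
$\tilde\Theta_t$ near $D'$. Lemma \ref{transport} turns it into a solution for
$\tilde\Theta_{t'}$ near $D$. Proposition \ref{noncritical} approximates the latter on $D$
by a solution for $\tilde\Theta_{t'}$ near $D'$. Starting with $\tilde\lambda$, we arrive
after finitely many steps at a form $\hat\lambda$ near $D'$ with
$T(\hat\lambda)\equiv\Theta$.

By (c), the maps of lemma \ref{transport} for the whole reversed path are defined and
close to the identity on a fixed neighborhood of $K$. The transport (\ref{transp}) is
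continuous in $\lambda$ and compatible with concatenation of paths. So if the finitely
many approximations on $D$ are close enough, $\hat\lambda$ and all intermediate forms stay
close to $\lambda$ near $K$.

(4) {\bf The homotopy.} Continue the homotopy of step (1) by the transports of step (3),
inserting a short segment at each approximation. Along the whole path, the ratio of the
$n$-th power to $\Omega$ runs through $e^{th}$ from $t=0$ to $t=1$. By (b) it then returns
along the same path, up to a factor in the right half-plane. Its continuous logarithm
therefore starts and ends at $0$, and it is small on $K$. Dividing by the corresponding
$n$-th root gives a homotopy of formal solutions over $K\cup E$ from $\sigma$ to
$\omega_{\hat\lambda}$, which stays close to $\sigma$ on $K$.
\end{proof}

\section{Semi-transversality}\label{semi}

It remains to justify the perturbations in proposition \ref{replace}. We adapt the notion
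used in \cite{Gr,Ko} to smooth complex valued data.

\begin{definition}
A vector field $L$ is {\it semi-transversal} to $\Sigma=\{s=0\}$ on a set $Z$ if, for some
$r$, the functions $s,Ls,\ldots,L^rs$ have no common zero on $Z$.
\end{definition}

\begin{lemma}\label{generic}
Let $n\geq2$ and $j\neq1$. Let $\sigma$ be a smooth nondegenerate $2$-form on an open
neighborhood $O$ of a compact set $Z\subset\R^m$. Then there is an arbitrarily
$\mathcal C^1$-small $1$-form $\mu$, with compact support in $O$, having the following
property. The field $L$ defined by (\ref{L}) for $\sigma'=\sigma+d\mu$ is semi-transversal
on $Z$ to $\{s=0\}$, where $s=Lx_1$.
\end{lemma}

\begin{proof}
The vector $(s,Ls,\ldots,L^ns)(p)\in\C^{n+1}$ is a smooth function of the $(n+1)$-jet of
$\mu$ at $p$. We show that it is a submersion on the open set of jets for which
$\sigma'(p)$ is nondegenerate.

Adding $u\,dx_i$ to $\mu$ adds $Wu$ to $s$, where the vector field $W$ is given by
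\[
(Wu)\,dx=n(n-1)\,dx_1\wedge dx_j\wedge du\wedge dx_i\wedge(\sigma')^{n-2}.
\]
By nondegeneracy, multiplication by $(\sigma')^{n-1}$ is injective on $1$-forms, and
multiplication by $(\sigma')^{n-2}$ is injective on $2$-forms. Hence $L(p)\neq0$, and
$W(p)\neq0$ for a suitable $i$. Choose an affine function $\ell$ vanishing at $p$, with
$L\ell(p)\neq0$ and $W\ell(p)\neq0$.

For $0\leq k\leq n$ take $u=\xi\ell^{k+1}$ with $\xi\in\C$. Both $s$ and $L$ change by
terms vanishing to order $k$ at $p$. The values $s(p),\ldots,L^{k-1}s(p)$ are therefore
unchanged, while $L^ks(p)$ changes by
\[
\xi\,(k+1)!\,W\ell(p)\,(L\ell(p))^k .
\]
These variations form a triangular system with nonzero diagonal, which proves
submersivity.

The jets for which all $n+1$ values vanish thus form a submanifold of real codimension
$2n+2>m$. By Thom's transversality theorem, there are arbitrarily small $\mu$ whose jets
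miss it over $Z$. Multiply such a form by a fixed cutoff function equal to $1$ near $Z$.
\end{proof}

\end{document}
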